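\documentclass[reqno]{amsbook}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{section}{chapter}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\bS}{\mathbb S}
\newcommand{\cS}{\mathcal S}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fy}{\mathfrak y}
\newcommand{\bp}{\mathbf p}
\newcommand{\PO}{\mathfrak{PO}}
\newcommand{\ks}{\mathfrak{ks}}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\NE}{NE}
\DeclareMathOperator{\As}{As}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ct}{ct}

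\begin{document}
\title{Disk potentials and primitive forms of compact toric manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the bulk-deformed potential function of Fukaya--Oh--Ohta--Ono for every compact toric manifold: it is Iritani's mirror potential evaluated at the inverse mirror map. We deduce that the Kodaira--Spencer isomorphism lifts to an isomorphism between the quantum connection and the Gauss--Manin system, and that Poincar\'e duality is the residue pairing of an explicit primitive form, whether or not the potential is Morse. This form is not $dy/y$ in general, but becomes $dy/y$ after a change of coordinates. The proof applies the non-equivariant ring isomorphism to approximations of the Borel construction and extrapolates in their dimension.
\end{abstract}

\maketitle

\chapter{Introduction}

\section{Introduction}

This paper computes the Landau--Ginzburg model that Lagrangian Floer theory assigns to a compact toric manifold, and identifies its Saito structure with quantum cohomology.

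Let $X$ be a compact toric manifold of complex dimension $n$, with no condition on $c_1(X)$. By counting holomorphic disks, Fukaya, Oh, Ohta and Ono \cite{F2} define a function $\PO_\fb(y_1,\dots,y_n)$ for each torus-invariant cycle $\fb$ with coefficients in the Novikov ring $\Lambda_0$. The main theorem of \cite{F3} has two parts. First, the Kodaira--Spencer map
\[
\ks_\fb:(H(X;\Lambda_0),\cup^\fb)\to\Jac(\PO_\fb)
\]
is a ring isomorphism. Second, if $\PO_\fb$ is Morse, the idempotent of a critical point $\fy$ has Poincar\'e square $1/Z(\fy)$, where $Z$ is a trace built from the product on Floer cohomology. The number $Z$ equals the Hessian determinant of $\PO_\fb$ to leading order, and exactly when $X$ is nef and $\deg\fb=2$. Equality in general is left open there, and is expected to fail \cite[Theorem 1.3.25, Remark 1.3.26]{F3}.

Put $\theta_i=y_i\partial/\partial y_i$ and $\Omega=dy_1\wedge\dots\wedge dy_n/(y_1\cdots y_n)$. Our main result is as follows.

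\begin{thm}\label{main}
Let $X$ and $\fb$ be arbitrary.
\begin{enumerate}
\item $\PO_\fb$ is Iritani's universal potential evaluated at the inverse mirror map. All its coefficients are given by an explicit hypergeometric recursion.
\item $\ks_\fb$ lifts to an isomorphism between the quantum connection and the Gauss--Manin system of $\PO_\fb$, which matches Poincar\'e duality with the higher residue pairing. In particular, for a unit $\rho_\fb$ given by the same recursion,
\begin{equation}\label{res}
\langle\alpha,\alpha'\rangle_{\rm PD}=\sum_{\fy\in{\rm Crit}(\PO_\fb)}\Res_\fy
\begin{bmatrix}\ks_\fb(\alpha)\,\ks_\fb(\alpha')\,\rho_\fb^2\,\Omega\\ \theta_1\PO_\fb,\dots,\theta_n\PO_\fb\end{bmatrix}.
\end{equation}
\item The factor $\rho_\fb^2$ cannot be omitted, already for the Hirzebruch surface $F_3$ with $\fb=0$. There is, however, always a change of coordinates after which the primitive form is $\Omega$.
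\end{enumerate}
\end{thm}

Precise statements are in Section \ref{sec:state}. Compared with \cite{F3}, three things change.
\begin{enumerate}
\item[(a)] The Morse hypothesis is removed.
\item[(b)] The right side of \eqref{res} is a Grothendieck residue and involves no Floer cohomology. The resulting Frobenius manifold comes from a primitive form in the sense of K.~Saito \cite{Sa}. Such an extension is proposed in \cite[Section 1.1]{F3}.
\item[(c)] The potential is determined exactly, in the coordinates $y_i$ given by Floer theory.
\end{enumerate}

\begin{rem}
\begin{enumerate}
\item For nef $X$ and bulk of degree two, the potential was computed by Chan, Lau, Leung and Tseng \cite{CLLT}, after Cho and Oh \cite{CO} in the Fano case. The relation with Seidel elements in Theorem \ref{thm:ring} was found for nef $X$ in \cite{CLLT,GI}.
\item Iritani \cite{I1,I2} constructed a mirror of the big equivariant quantum cohomology from shift operators. Coates, Corti, Iritani and Tseng \cite{CCIT} matched its higher residue pairing with Poincar\'e duality. These mirrors are not defined by counting disks. Iritani asks in the introduction of \cite{I2} whether his inverse mirror map generates open Gromov--Witten invariants, and the same relation is anticipated by Smith \cite{Sm}. Theorem \ref{main}.1 answers this question. The construction in Section \ref{sec:shift} is Iritani's, and Proposition \ref{pairing} is a form of the pairing theorem of \cite{CCIT}. We prove them in the form that we need.
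\item Primitivity of $\Omega$, or the corresponding period formula, is known for potentials with generic point constraints on $\C P^2$ \cite{Gr} and on toric Fano surfaces \cite{HLZ}. Corrections to the residue pairing are discussed in \cite{CLS}. Potentials of $F_3$ and $F_4$ for perturbed complex structures are computed in \cite{Au,Ji}; unlike the torus-invariant counts used here, they depend on the perturbation.
\item Approximations of the Borel construction are standard in equivariant Gromov--Witten theory \cite{Gi} and were used for disks in \cite{KLZ}. Extrapolating to $N=0$ imitates the replica trick of statistical physics.
\end{enumerate}
\end{rem}

We outline the proof. The main step, in Section \ref{sec:borel}, is an equivariant version of the ring isomorphism. We apply the theorem of \cite{F3} to an $X$-bundle over $\prod_i\C P^{N_i-1}$. Its potential contains that of $X$, together with unknown terms from disks that move in the base. These terms form a symmetric function independent of $N$. Hence the relations in the Jacobian ring are polynomial in $N$, and at $N=0$ the unknown terms disappear. Section \ref{sec:shift} shows that the equivariant isomorphism determines the potential. Chapter 3 treats pairings and coordinates. We work within the foundations of \cite{F3}. Kuranishi structures are handled only in Chapter 4, which proves that disk counts are local.

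\section{Notations and terminologies}

Let $\Sigma$ be the fan of $X$, with primitive ray generators $v_1,\dots,v_m\in\Z^n$. We identify a cone with its set of rays. The letter $a$ denotes a nonzero cone and $\sigma$ a maximal cone, or its fixed point. The invariant cycle $D_a$ has equivariant class $u_a=\prod_{j\in a}u_j\in H_\T(X)$. The equivariant parameters are $\lambda_i=\sum_jv_{j,i}u_j$.

Let $L$ be a Lagrangian torus orbit. Intersection numbers $\beta_j=\beta\cdot D_j$ identify $H_2(X,L;\Z)$ with $\Z^m$. Put $\partial\beta=\sum\beta_jv_j$ and $|\beta|=\sum\beta_j$, so that $H_2(X;\Z)=\ker\partial$. Let $\NE$ be the monoid of lattice points in the Mori cone. If $d\in\ker\partial$ has $d_j\ge0$ for all $j$ outside some cone, then $d\in\NE$.

For $k\in\Z^n$, let $\Psi(k)\in\Z^m_{\ge0}$ be the unique vector supported on a cone with $\partial\Psi(k)=k$. The set
\[
M=\{\Psi(k)+d\mid k\in\Z^n,\ d\in\NE\}
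\]
is a monoid containing $\Z_{\ge0}^m$. It contains the class of every stable disk \cite[Theorem 11.1]{F1}. Write $z^\beta$ for the monomials of $\C[M]$, and put $Q^d=z^d$ and $x_k=z^{\Psi(k)}$.

Take a variable $w_a$ for each $a$ with $\dim a\ge2$, and put $K=\C[[\NE]][[w]]$. Fix an integral ample class $\omega_0$. The \emph{order} of $Q^dw^I$ is $\omega_0\cdot d+|I|$. Let $\fm_p$ be the ideal of series of order at least $p$, and $\fm=\fm_1$. Put $V\hot K=\varprojlim V\otimes K/\fm_p$ and
\[
R=\Big(\bigoplus_k\C x_k\Big)\hot K,\qquad H=H_\T(X)\hot K.
\]
Thus $R$ is the completion of $\C[M][w]$. Its reduction $R_0=R/\fm R$ is the Stanley--Reisner ring, isomorphic to $H_\T(X)$ by $z_j\mapsto u_j$. The ring $H$ carries the equivariant quantum product $*$ at $\tau=\sum w_au_a$. As usual, we identify symplectic and algebraic Gromov--Witten invariants \cite{Si}. We write $R\{\hbar\}$ and $H\{\hbar\}$ for the completions of $R[\hbar]$ and $H[\hbar]$ along the $\fm_p$. The grading is
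\[
\deg z^\beta=|\beta|,\qquad\deg w_a=1-\dim a,\qquad\deg u_j=\deg\hbar=1.
\]
Define derivations by $\partial_jz^\beta=\beta_jz^\beta$ for rays and $\partial_a=\partial/\partial w_a$ for $\dim a\ge2$. They act on $H$ through $K$. Put $\theta_i=\sum_jv_{j,i}\partial_j$; this derivation is $K$-linear.

For a list $\bp=(a_1,\dots,a_\ell)$ of cones of dimension at least two, let $c(\beta;\bp)$ be the count of stable disks of class $\beta$ through the $D_{a_i}$ and a point of $L$ \cite[Section 6]{F2}. The \emph{universal potential} is
\[
W=\sum_{\beta,\ell,\bp}\frac{c(\beta;\bp)}{\ell!}\,w_{a_1}\cdots w_{a_\ell}\,z^\beta\in R.
\]
It is homogeneous of degree one by the dimension formula, and $W\equiv W_0:=z_1+\dots+z_m$ modulo $\fm$ by \cite[Theorem 11.1]{F1}.

Let $A$ be the ring $\Lambda\langle\!\langle y,y^{-1}\rangle\!\rangle_0^{\mathring P}$ of \cite{F3}, and $\Lambda$ the fraction field of $\Lambda_0$. By \cite[Lemma 1.3.4]{F3}, $A=\prod_k\Lambda_0x_k$, where $z_j$ is now the monomial in $T$ and $y$ attached to $D_j$. For $\fb=b_0X+\sum b_aD_a$ with $b_0,b_a\in\Lambda_0$, \emph{specialization at $\fb$} is the substitution
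\[
f\mapsto f_\fb:\qquad z_j\mapsto e^{b_j}z_j,\qquad w_a\mapsto b_a.
\]
It converges on homogeneous elements (Lemma \ref{spec}). By the divisor axiom \cite[Section 2.4]{F3}, $\PO_\fb=b_0+W_\fb$ and $\partial\PO_\fb/\partial b_a=(\partial_aW)_\fb$. We use the ring isomorphism of \cite{F3} in the following form.

\begin{thm}[{\cite[Theorems 1.1.1, 2.4.1, 2.6.1 and Section 2.11]{F3}}]\label{fooo}
For every compact toric manifold and every $\fb$, the assignment $1\mapsto1$, $[D_a]\mapsto(\partial_aW)_\fb$ defines a $\Lambda_0$-algebra isomorphism $\ks_\fb$ from $(H(X;\Lambda_0),\cup^\fb)$ to the quotient $\Jac(\PO_\fb)$ of $A$ by the closure of the ideal $(\theta_1\PO_\fb,\dots,\theta_n\PO_\fb)$.
\end{thm}

\section{Statement of the results}\label{sec:state}

Let $S_k\in H$ be the equivariant Seidel element of the cocharacter $k$, normalized as in \cite{I1}.

\begin{thm}\label{thm:ring}
There is a unique $K$-algebra isomorphism $\ks^\T:(H,*)\to R$ with $\ks^\T(u_a)=\partial_aW$ for all $a$. It satisfies $\ks^\T(S_k)=x_k$.
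\end{thm}

By homogeneity, $W$ is the image of $c_1^\T(X)+\sum(1-\dim a)w_au_a$. So the disk counts are the coefficients of this class in the basis of Seidel elements.

To compute them, define a continuous $K[\hbar^{\pm1}]$-linear map by
\begin{equation}\label{I}
\cI(z^\beta)=\sum_{d\in H_2(X;\Z)}Q^d\prod_{j=1}^m\frac{\prod_{c\le0}(u_j+c\hbar)}{\prod_{c\le d_j-\beta_j}(u_j+c\hbar)}.
\end{equation}
A term vanishes unless $\{j\mid d_j<\beta_j\}$ is a cone, so only $d\in\NE$ occur for $\beta\in M$. We expand the right side in $\hbar^{-1}$.

\begin{thm}\label{thm:mirror}
There is a unique $G\in R\{\hbar\}$ with $G\equiv W_0\bmod\fm$ and
\begin{equation}\label{rec}
\cI\big(e^{(G-W_0)/\hbar}\big)=1+\tau/\hbar+O(\hbar^{-2}).
\end{equation}
It is homogeneous of degree one, and $W=G|_{\hbar=0}$.
\end{thm}

Modulo $\fm$, the map $\cI$ restricts to the bijection
\begin{equation}\label{fall}
\Theta_0:R_0[\hbar]\to H_\T(X)[\hbar],\qquad x_k\mapsto\prod_j\prod_{0\le c<\Psi_j(k)}(u_j-c\hbar).
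\end{equation}
If $G_p$ is the part of $G$ of order $p$, then the part of order $p$ of the left side of \eqref{rec} is $\Theta_0(G_p)/\hbar$ plus an expression in lower orders. Hence \eqref{rec} is a recursion with a unique solution. It is Iritani's characterization of the inverse mirror map and the primitive form \cite[Theorem 1.5]{I2}. Put
\[
\zeta=e^{(G-W)/\hbar},\qquad\rho=\zeta|_{\hbar=0}.
\]

The \emph{Gauss--Manin system} of $\PO_\fb$ is
\[
\mathcal H_\fb=A[[\hbar]]\,\Omega\Big/\sum_i(\hbar\theta_i+\theta_i\PO_\fb)A[[\hbar]]\,\Omega.
\]
We recall the stationary phase description of its higher residue pairing; see \cite{Ph} and \cite[Section 6]{CCIT}. For a function $F$, let $h=\det(\theta_i\theta_jF)$, let $(h^{ij})$ be the inverse of the matrix $(\theta_i\theta_jF)$, and let $F_{\ge3}$ be the part of $F(ye^\eta)$ of degree at least three in $\eta$. Put
\[
\As f=\exp\Big(-\frac\hbar2\sum h^{ij}\partial_{\eta_i}\partial_{\eta_j}\Big)\Big(f(ye^\eta)\,e^{F_{\ge3}/\hbar}\Big)\Big|_{\eta=0}.
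\]
This is a power series in $\hbar$ whose coefficients are polynomials in $h^{-1}$ and the derivatives of $f$ and $F$. A bar denotes $\hbar\mapsto-\hbar$.

Take $F=\PO_\fb$. Its critical points $\fy$ are isolated, so the power series ring $\mathcal O_\fy$ at $\fy$ is finite and free over $\Lambda[[\lambda]]$ via $\lambda_i\mapsto\theta_iF$. Set
\begin{equation}\label{P}
P^\lambda(f,g)=\sum_\fy\Tr_{\mathcal O_\fy/\Lambda[[\lambda]]}\big(h^{-1}\,\overline{\As f}\,\As g\big).
\end{equation}
This is the sum, over the critical points of $F-\lambda\cdot\log y$, of products of stationary phase expansions. It is regular at $\lambda=0$, as our proof also shows, and the \emph{higher residue pairing} $P$ is its value there. The constant term of $P(f,g)$ in $\hbar$ is the sum of the Grothendieck residues of $fg\,\Omega$, by the trace formula for residues \cite[Chapter 5]{GH}.

\begin{thm}\label{thm:saito}
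For every $\fb$ there is a $\Lambda_0[[\hbar]]$-linear isomorphism $\Theta_\fb:\mathcal H_\fb\to H(X;\Lambda_0)[[\hbar]]$ with the following properties.
\begin{enumerate}
\item $\Theta_\fb(\zeta_\fb\Omega)=1$, and $\Theta_\fb(\ks_\fb(\alpha)\rho_\fb\Omega)\equiv\alpha\bmod\hbar$.
\item The family $\Theta_\fb$ is homogeneous. It intertwines $\hbar\,\partial/\partial b_a+\partial\PO_\fb/\partial b_a$ with $\hbar\,\partial/\partial b_a+[D_a]\cup^\fb$.
\item $P(f,g)=\langle\overline{\Theta_\fb f},\Theta_\fb g\rangle_{\rm PD}$.
\end{enumerate}
In particular \eqref{res} holds. If $\PO_\fb$ is Morse, then $Z(\fy)=h(\fy)/\rho_\fb(\fy)^2$.
\end{thm}

The first derivatives of $\zeta_\fb\Omega$ thus correspond to the constant classes $[D_a]$. This says that $\zeta_\fb\Omega$ is a primitive form, and that its Frobenius manifold is the big quantum cohomology.

\begin{thm}\label{thm:coord}
There are $\xi_1,\dots,\xi_n\in\fm R$, homogeneous of degree zero, with the following property. For every $\fb$, the substitution $y_i\mapsto y_i\exp(\xi_i)_\fb$ defines an automorphism $\Xi_\fb$ of $A$, and $\Xi_\fb(\zeta_\fb\Omega)=\Omega$ in the Gauss--Manin system of $\Xi_\fb(\PO_\fb)$. In the new coordinates \eqref{res} holds with $\rho_\fb=1$.
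\end{thm}

\section{Projective plane: an example}

Let $X=\C P^2$, keep only the variable $w=w_{\{1,2\}}$ of one fixed point, and work modulo $Q$. Since $u_1u_2=u_{\{1,2\}}$, Theorem \ref{thm:ring} gives
\[
\partial W/\partial w=(\partial_1W)(\partial_2W).
\]
This is the edge-cutting recursion for labelled bipartite trees. The complete bipartite graph on $k$ and $l$ vertices has $k^{l-1}l^{k-1}$ spanning trees. Hence
\[
W\equiv z_1+z_2+z_3+\sum_{k,l\ge1}\frac{k^{l-1}l^{k-1}}{k!\,l!}\,w^{k+l-1}z_1^kz_2^l.
\]
The series is infinite, which decides the alternative in the example that closes \cite[Section 2.11]{F3}. The recursion \eqref{rec} gives
\[
G\equiv W_0+wz_1z_2+\tfrac12w^2(z_1^2z_2+z_1z_2^2+\hbar z_1z_2)+O(w^3).
\]
So $\rho^2$ corresponds to $1+w^2[{\rm pt}]$ modulo $Q$, and the factor $\rho^2$ is needed even for $\C P^2$.

\chapter{Equivariant ring isomorphism}

\section{Specialization}

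Let $\phi_k=\prod_ju_j^{\Psi_j(k)}$ and $\widehat H=\prod_k\Lambda_0\phi_k$. The module $\widehat H$ is finite and free over $\Lambda_0[[\lambda]]$, with quotient $H(X;\Lambda_0)$ by the ideal $(\lambda)$.

\begin{lem}\label{spec}
A homogeneous $K[\hbar]$-linear map between two of the modules $R\{\hbar\}$, $H\{\hbar\}$ specializes at each $\fb$ to a continuous map between the corresponding modules $A[[\hbar]]$, $\widehat H[[\hbar]]$. Specialization is compatible with composition.
\end{lem}

\begin{proof}
Use the bases $x_k$ and $\phi_k$. If the map has degree $\delta$, the monomial $Q^dw^I\hbar^r$ can occur in the entry from $k$ to $l$ only when
\[
|\Psi(k)|-\deg w^I=|\Psi(l)|+|d|+r-\delta.
\]
All $w_a$ have negative degree, so fixing $l,d,r$ leaves finitely many $k$ and $I$. Only finitely many $d$ have area below a given bound. Thus all the sums involved converge.
\end{proof}

\begin{lem}\label{formal}
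The assignment $1\mapsto1$, $[D_a]\mapsto\partial_aW$ defines a $K$-algebra homomorphism from the non-equivariant quantum cohomology $H(X;\C)\otimes K$ to $R/(\theta_1W,\dots,\theta_nW)$.
\end{lem}

\begin{proof}
Choose $k_1,\dots,k_B$ such that the $\phi_{k_s}$ give a basis of $H(X;\C)$, and put $f_s=\prod_j(\partial_jW)^{\Psi_j(k_s)}$. We have $R_0/(\theta W_0)=H(X;\C)$. By induction on the order, every homogeneous $f\in R$ can therefore be written as
\[
f=\sum c_sf_s+\sum g_i\,\theta_iW
\]
with homogeneous $c_s\in K$ and $g_i\in R$.

Suppose that $f_\fb$ vanishes in $\Jac(\PO_\fb)$ for every $\fb$. The $(f_s)_\fb$ are the images under $\ks_\fb$ of quantum monomials in the divisors. These monomials form a basis of $H(X;\Lambda_0)$, because they do so modulo the maximal ideal. Theorem \ref{fooo} gives $(c_s)_\fb=0$.

Write $c_s=\sum_dc_{s,d}(w)Q^d$. The $c_{s,d}$ are polynomials, by homogeneity. For complex $\fb$, each power of $T$ in $(c_s)_\fb$ has as its coefficient a finite sum $\sum_dc_{s,d}(b)e^{\sum b_jd_j}$. Distinct characters are linearly independent, so $c_s=0$ and $f\in(\theta W)$.

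Apply this to the elements $f$ that express the linear relations among the $[D_a]$ and the formulas for their quantum products.
\end{proof}

\section{The Borel construction}\label{sec:borel}

\begin{prop}\label{equiv}
There is a unique $K$-algebra isomorphism $\ks^\T:(H,*)\to R$ with $\ks^\T(u_a)=\partial_aW$.
\end{prop}

\begin{proof}
\emph{Step 1: the bundle.} Let $N=(N_1,\dots,N_n)$ with $N_i\ge2$. Let $Y$ be the toric $X$-bundle over $\prod_i\C P^{N_i-1}$ with rays $(v_j,0)$ and
\[
\nu_{i,r}=(0,e_{i,r})\quad(1\le r<N_i),\qquad\nu_{i,N_i}=\Big(-e_i,-\sum_{r<N_i}e_{i,r}\Big).
\]
Its cones are the unions of a cone of $\Sigma$ with a set $J$ of pairs $(i,r)$ that omits at least one pair for each $i$. It is a compact toric manifold, associated with a principal $(\C^*)^n$-bundle. Write its disk classes as $(\beta,l)$ with $l=(l_{i,r})$, and its monomials as $z^\beta t^l$. We call $(l_{i,r})_r$ the $i$-th block of $l$.

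Let $K_Y\to K$ send $Q^d$ to zero unless $d$ is a fiber class, and $w_a$ to zero unless $a\in\Sigma$. This is a graded ring homomorphism, because the fiber classes form a face of the Mori cone of $Y$. Genus zero invariants of $Y$ in fiber classes are integrals over the base of the equivariant invariants of $X$ \cite{Gi}. So, after this base change, the classes $[D_a]$ of $Y$ with $a\in\Sigma$ satisfy every polynomial relation that holds among the $u_a$ in $(H,*)$.

Write an element of $M_Y$ as $(\beta,l)=\Psi_Y(k)+d$. Each block of $\Psi_Y(k)$ contains a zero, so $d$ has degree $\min_rl_{i,r}$ over $\C P^{N_i-1}$. Hence $d$ is a fiber class exactly when every block of $l$ contains a zero, and then $\beta\in M$. The base change of $R_Y$ is therefore the completion of
\[
R[t]\Big/\Big(\prod_rt_{i,r}:i=1,\dots,n\Big).
\]

\emph{Step 2: its potential.} Suppose that every block of $l$ contains a zero, and let $J$ be the support of $l$. Project a stable disk of class $(\beta,l)$ to $\C P^{N_i-1}$. For $(i,r)\notin J$, its intersection number with the $r$-th hyperplane is zero, and every component contributes nonnegatively. Thus the projected spheres are constant and the projected disks miss that hyperplane.

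The stable disk therefore lies in the toric open set obtained by removing the divisors indexed by the complement of $J$. The $\nu_{i,r}$ with $(i,r)\in J$ project to part of a basis of the lattice of the base, so this open set is the product of $X\times\C^J$ with a complex torus. For the same reason, stable disks of class $(\beta,l|_J)$ in $X\times(\C P^1)^J$ stay in $X\times\C^J$.

By Proposition \ref{local}, the counts in $Y$ and in $X\times(\C P^1)^J$ agree. Permuting the factors $\C P^1$ is a toric isomorphism. So the count depends on $N$ and $l$ only through the partition $\mu$ formed by the nonzero entries of $l$. For $l=0$ it is $c(\beta;\bp)$. Consequently the base change of $W_Y$ is
\[
\cW=\sum_\mu W_\mu\,m_\mu(t),\qquad W_\mu\in R,\quad W_\emptyset=W.
\]
Here $m_\mu$ is the monomial symmetric function, and $W_\mu$ is independent of $N$ and homogeneous of degree $1-|\mu|$.

Fix $p$ and put $\bar R=R/\fm_pR$. There is $C$ such that $\bar R$ has no elements of degree less than $-C$. Hence $\cW$ and the $\partial_a\cW$ become polynomials over $\bar R$ in finitely many power sums $\pi_e=\sum_{i,r}t_{i,r}^e$, $e\ge1$. These polynomials do not depend on $N$. Moreover
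\[
\cW\equiv W_0+\pi_1\bmod\fm,\qquad\partial_a\cW|_{\pi=0}=\partial_aW.
\]

\emph{Step 3: solving for the base variables.} Put $\partial_{i,r}=t_{i,r}\partial/\partial t_{i,r}$. The Jacobian ideal of $Y$ is generated by
\begin{equation}\label{gens}
\partial_{i,r}\cW-\partial_{i,N_i}\cW,\qquad\theta_i\cW-\partial_{i,N_i}\cW.
\end{equation}
Substitute $t_{i,r}=s_i$ for all $r$, so that $\pi_e=\sum_iN_is_i^e$. The first family in \eqref{gens} vanishes by symmetry. The second vanishes if
\[
\sum_ee\,s_i^e\,\frac{\partial\cW}{\partial\pi_e}=\theta_i\cW\qquad(i=1,\dots,n).
\]
This system has the form $s_i=\theta_iW_0+F_i(s,N)$ with $F_i\in\fm\bar R[s,N]$. Since $\fm\bar R$ is nilpotent, finitely many iterations give a solution $s_i(N)\in\bar R[N]$. It is homogeneous of degree one if we put $\deg N_i=0$.

\emph{Step 4: extrapolation.} Let $\Phi$ be a polynomial over $K/\fm_p$, homogeneous of degree $\delta$, such that $\Phi((u_a)_a)=0$ in $(H/\fm_pH,*)$. Put
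\[
f(N)=\Phi((\partial_a\cW)_a)\big|_{\pi_e=\sum_iN_is_i(N)^e}\in\bar R[N].
\]
It is homogeneous of degree $\delta$. Let the $N_i$ be integers at least two. By Step 1 and Lemma \ref{formal} for $Y$, the element $\Phi((\partial_a\cW)_a)$ lies in the ideal of $\bar R[t]$ generated by \eqref{gens} and the products $\prod_rt_{i,r}$. By Step 3, $f(N)$ lies in the ideal of $\bar R$ generated by the $s_i(N)^{N_i}$.

That ideal has no nonzero element of degree less than $\min_iN_i-C$. So $f(N)=0$ whenever all $N_i$ are large. As $f$ is a polynomial, it vanishes identically. In particular
\[
\Phi((\partial_aW)_a)=f(0)=0.
\]

The $u_j$ generate $H/\fm_pH$, since they do so modulo $\fm$, and the ideal of relations among the $u_a$ is homogeneous. We thus obtain a unique homomorphism $H/\fm_pH\to\bar R$ with $u_a\mapsto\partial_aW$. Modulo $\fm$ it is the isomorphism $u_j\mapsto z_j$. Both sides are free over $K/\fm_p$, so it is an isomorphism. Now let $p\to\infty$.
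\end{proof}

\section{Shift operators and the potential function}\label{sec:shift}

We first show that Proposition \ref{equiv} leaves no freedom in $W$.

\begin{prop}\label{rigid}
Let $F,F'\in R$ be congruent to $W_0$ modulo $\fm$. Suppose that a $K$-algebra automorphism $\Phi$ of $R$ satisfies $\Phi(\partial_aF)=\partial_aF'$ for all $a$. Then $F=F'$ and $\Phi={\rm id}$.
\end{prop}

\begin{proof}
Suppose that $F\equiv F'\bmod\fm_p$, where $p\ge1$. The $\partial_jF$ generate $R/\fm_pR$, so $\Phi\equiv{\rm id}\bmod\fm_p$. Then $\partial_a(F'-F)\in\fm_pR$ for $\dim a\ge2$. The part of $F'-F$ of order $p$ therefore does not involve $w$. Write it as $\sum_dQ^df_d$ with $f_d\in R_0$ and $d\ne0$.

The coefficient of $Q^d$ in $\Phi-{\rm id}$ is a derivation $\delta_d$ of $R_0$, and
\[
d_jf_d+\partial_jf_d=\delta_d(z_j).
\]
Fix $\sigma$, and let $|_\sigma$ set $z_i=0$ for $i\notin\sigma$. Since $\partial d=0$ and $d\neq0$, there is $j\notin\sigma$ with $d_j\ne0$. Apply $\delta_d$ to the relation $z_j\prod_{i\in\sigma}z_i=0$ and restrict. This gives $\delta_d(z_j)|_\sigma=0$. Also $(\partial_jf_d)|_\sigma=0$. Hence $f_d|_\sigma=0$ for every $\sigma$, and so $f_d=0$. The proposition follows by induction on $p$.
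\end{proof}

Let $\nabla_a=\hbar\partial_a+u_a*$. These operators commute. Let $\nabla^0_j=\hbar\partial_j+u_j\cup$ for rays, and $\nabla_a^0=\hbar\partial_a$ otherwise. Let $\Psi^\sigma(k)\in\Z^m$ be the vector supported on $\sigma$ with boundary $k$. On equivariant cohomology with coefficients in $\C(\lambda,\hbar)\hot K$, define
\begin{equation}\label{cS}
(\cS_kf)|_\sigma=Q^{\Psi(k)-\Psi^\sigma(k)}\prod_{j\in\sigma}\frac{\prod_{c\le0}(u_j|_\sigma+c\hbar)}{\prod_{c\le-\Psi_j^\sigma(k)}(u_j|_\sigma+c\hbar)}\;f|_\sigma(\lambda-\hbar k).
\end{equation}
We use the following results \cite[Sections 2--3, Theorem 3.14]{I1}, \cite[Sections 2.3, 3.1]{I2}.
\begin{enumerate}
\item[(i)] The fundamental solution $\mathsf M$ of the quantum connection is homogeneous of degree zero, and is the identity modulo $\fm$. It satisfies $\mathsf M\nabla_a=\nabla_a^0\mathsf M$ and $\mathsf M1=1+\tau/\hbar+O(\hbar^{-2})$.
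\item[(ii)] The shift operator $\bS_k=\mathsf M^{-1}\cS_k\mathsf M$ preserves $H\{\hbar\}$. At $\hbar=0$ it is $S_k*$.
\end{enumerate}

Formula \eqref{cS} shows that $\cS_k\cS_l=Q^{\Psi(k)+\Psi(l)-\Psi(k+l)}\cS_{k+l}$ and $\nabla_j^0\cS_k=\cS_k(\nabla_j^0+\hbar\Psi_j(k))$. So $x_k\mapsto\cS_k$ and $x_k\mapsto\bS_k$ define actions $f\mapsto f(\cS)$ and $f\mapsto f(\bS)$ of $R\{\hbar\}$, and
\[
[\nabla_a,f(\bS)]=\hbar(\partial_af)(\bS).
\]
Put $\Theta(f)=f(\bS)1$. By \eqref{cS}, $\Theta$ preserves degrees and reduces to \eqref{fall} modulo $\fm$. It is therefore an isomorphism $R\{\hbar\}\to H\{\hbar\}$. With $g_a=\Theta^{-1}(u_a)$ we have
\begin{equation}\label{conn}
\nabla_a\Theta(f)=\Theta(\hbar\partial_af+g_af).
\end{equation}

Since the $\nabla_a$ commute, $\partial_ag_{a'}=\partial_{a'}g_a$. Since $g_j\equiv z_j\bmod\fm$, no $g_j$ has a term depending on $\hbar$ alone. Integrating monomial by monomial, we find a unique $G\equiv W_0\bmod\fm$ with $\partial_aG=g_a$. It is homogeneous of degree one.

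\begin{proof}[Proof of Theorems \ref{thm:ring} and \ref{thm:mirror}]
By (ii), $\Theta|_{\hbar=0}$ is a ring isomorphism $R\to(H,*)$. It sends $x_k$ to $S_k$ and $\partial_aG|_{\hbar=0}$ to $u_a$. Apply Proposition \ref{rigid} to its composition with $\ks^\T$. We obtain $G|_{\hbar=0}=W$ and $\ks^\T(S_k)=x_k$.

It remains to show that $G$ satisfies \eqref{rec}. Comparing terms in \eqref{I} at each fixed point gives
\[
\cI(x_kf)=\cS_k\cI(f),\qquad\nabla_a^0\cI(f)=\cI(\hbar\partial_af+f\partial_aW_0).
\]
Hence $\cI(e^{(G-W_0)/\hbar})$ solves the equations $\nabla_a^0J=g_a(\cS)J$. So does $\mathsf M1$, by (i) and (ii). Both are congruent to $1$ modulo $\fm$.

Consider the lowest order part of their difference. The equations with $\dim a\ge2$ show that it does not involve $w$. Let $Q^dJ_d$ be one of its terms. Given $\sigma$, choose $j\notin\sigma$ with $d_j\ne0$. At $\sigma$, both $u_j$ and $\cS_{v_j}$ vanish modulo $\fm$. The $j$-th equation then gives $\hbar d_jJ_d|_\sigma=0$. So the two solutions agree, and \eqref{rec} follows from (i).
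\end{proof}

\section{The Gauss--Manin system}

Put $\Theta_W(f)=\Theta(f/\zeta)$ and $\nabla_a^W=\hbar\partial_a+\partial_aW$. By \eqref{conn},
\begin{equation}\label{GM}
\nabla_a\Theta_W=\Theta_W\nabla_a^W,\qquad\lambda_i\Theta_W=\Theta_W\circ(\hbar\theta_i+\theta_iW).
\end{equation}
The second identity is a linear combination of the first ones, because $\theta_i$ vanishes on $K$.

\begin{proof}[Proof of Theorem \ref{thm:saito}.1 and 2]
By Lemma \ref{spec}, $\Theta_W$ and its inverse specialize to mutually inverse maps between $A[[\hbar]]$ and $\widehat H[[\hbar]]$. By \eqref{GM}, the quotient by the images of the operators $\hbar\theta_i+\theta_i\PO_\fb$ corresponds to the quotient by $(\lambda)$. This defines $\Theta_\fb$, and Statement 2 is the specialization of \eqref{GM}.

We have $\Theta_W(\zeta)=1$ and $\Theta_W(\ks^\T(\alpha)\rho)\equiv\alpha\bmod\hbar$. Modulo $(\lambda)$, the specialization of $\ks^\T$ is $\ks_\fb$, since both send $[D_a]$ to $(\partial_aW)_\fb$. This gives Statement 1.
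\end{proof}

\section{Hirzebruch surface $F_3$: an example}\label{sec:F3}

Take $v_1=(1,0)$, $v_2=(0,1)$, $v_3=(-1,3)$, $v_4=(0,-1)$ and $\fb=0$. The monoid $\NE$ is generated by $E=(1,-3,1,0)$ and $F=(0,1,0,1)$. Since $u_1u_3=0$, the coefficient of $Q^E$ in $\cI(1)$ is
\[
\frac{u_2(u_2-\hbar)(u_2-2\hbar)}{(u_1+\hbar)(u_3+\hbar)}=2u_2-\frac{3u_2^2+2u_2(u_1+u_3)}\hbar+O(\hbar^{-2}).
\]
By \eqref{rec} and \eqref{fall}, the coefficient of $Q^E$ in $G$ is $3z_2^2+2z_1z_2+2z_2z_3+\hbar z_2$. Therefore
\[
W=W_0+Q^E(3z_2^2+2z_1z_2+2z_2z_3)+\cdots,\qquad\rho=1+Q^Ez_2+\cdots.
\]

By homogeneity, a class $d=aE+cF\ne0$ occurring in $(\ks^\T)^{-1}(\rho^2)$ has $|d|=2c-a\le0$, so $a\ge1$. Hence $E$ has strictly smaller area than every other such class. For every K\"ahler form, the leading term of $\ks_0^{-1}(\rho_0^2)-1$ is thus $2Q^E[D_2]\ne0$. Since Poincar\'e duality is nondegenerate, \eqref{res} becomes false if $\rho_0^2$ is omitted.

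The potential is Morse here. Indeed, $F_3$ is deformation equivalent to $F_1$, whose quantum cohomology is $\Lambda[x]/(x^4+q_1x^3-q_1^2q_2)$ with $q_1,q_2$ powers of $T$. This ring is reduced because $27q_1^2+256q_2\ne0$, and \cite[Proposition 1.3.16]{F3} applies. So $Z(\fy)\ne h(\fy)$ at some critical point. This is the counterexample expected in \cite[Remark 1.3.26]{F3}.

\chapter{Coincidence of pairings}

\section{Poincar\'e duality is the higher residue pairing}

By Theorem \ref{thm:ring}, $R$ is finite and free over $\C[\lambda]\hot K$ via $\lambda_i\mapsto\theta_iW$. Over $\C(\lambda)\hot K$ it splits, by Hensel's lemma, into factors indexed by the fixed points $\sigma$. The factor $\sigma$ is a critical point of $W-\lambda\cdot\log y$. Modulo $\fm$, it is given by $z_j=u_j|_\sigma$, and $h=\prod_{j\in\sigma}u_j|_\sigma$ there. So we can define $P^\lambda$ on $R\{\hbar\}$ by formula \eqref{P}, with $F=W$ and the trace of $R$. Let $(\ ,\ )$ be the equivariant Poincar\'e pairing.

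\begin{prop}\label{pairing}
$P^\lambda(f,g)=(\overline{\Theta_Wf},\Theta_Wg)$.
\end{prop}

\begin{proof}
Formal Gaussian integrals admit integration by parts and differentiation in parameters \cite[Section 6]{CCIT}. Hence the operator $\hbar\theta_i+\theta_iW$, applied to either argument, multiplies $P^\lambda$ by $\lambda_i$, and
\begin{equation}\label{flat}
\hbar\partial_aP^\lambda(f,g)=P^\lambda(f,\nabla_a^Wg)-P^\lambda(\nabla_a^Wf,g).
\end{equation}
For a ray, $\partial_j$ differs from a derivative at fixed $y$ by a constant combination of the $\theta_i$, whose two contributions to \eqref{flat} cancel. By \eqref{GM} and the Frobenius property, the right side of the proposition obeys the same rules.

We first work modulo $\fm$. At the critical point $\sigma$ we have
\[
\As(\nabla_j^Wf)=u_j|_\sigma\As f.
\]
For $j\in\sigma$ this is integration by parts, and for $j\notin\sigma$ both sides vanish. The $\nabla_j^W$ generate $R_0[\hbar]$ from $1$, so $\As f=\Theta_0(f)|_\sigma\As1$. Here $\As1$ is a product of $n$ Stirling series. Its logarithm is odd in $\hbar$, so $\overline{\As1}\,\As1=1$. The claim modulo $\fm$ is now the localization formula for $(\ ,\ )$.

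Transport the difference of the two pairings to $H\{\hbar\}$, and evaluate it on the basis of fixed point idempotents. Consider its part of lowest order. By \eqref{flat} with $\dim a\ge2$, this part does not involve $w$. If $B_{\sigma\sigma'}Q^d$ is one of its terms, then \eqref{flat} for rays gives
\[
(\hbar d_j+u_j|_\sigma-u_j|_{\sigma'})B_{\sigma\sigma'}=0
\]
in $\C(\lambda)[[\hbar]]$. Some $d_j$ is nonzero, so $B_{\sigma\sigma'}=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:saito}.3]
Take $f=x_k$ and $g=x_l$. Multiply a given coefficient of $\hbar$ in Proposition \ref{pairing} by a large power of the norm of $h$. The result is an identity between homogeneous elements of $\C[\lambda]\hot K$, so it specializes at $\fb$.

By Lemma \ref{spec} and Theorem \ref{thm:ring}, $A$ is free over $\Lambda_0[[\lambda]]$, and a homogeneous basis of $R$ specializes to a basis of $A$. Traces and norms therefore commute with specialization. By continuity, the identity extends to all $f,g\in A[[\hbar]]$.

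The ring $A\otimes_{\Lambda_0[[\lambda]]}\Lambda[[\lambda]]$ is finite over $\Lambda[[\lambda]]$. It is the product of the completions of $A\otimes_{\Lambda_0}\Lambda$ at the points of $\Jac(\PO_\fb)\otimes\Lambda$, which are the critical points \cite[Proposition 1.3.16]{F3}. By Taylor expansion, these completions are the rings $\mathcal O_\fy$. In characteristic zero the Jacobian $h$ of the finite map $\Lambda[[\lambda]]\to\mathcal O_\fy$ is nonzero, and so is its norm. We may thus divide by the norm again. This identifies \eqref{P} with the specialized equivariant Poincar\'e pairing, which is regular in $\lambda$. Setting $\lambda=0$ proves Statement 3.

At $\hbar=0$, Statements 1 and 3 give \eqref{res}. In the Morse case, the idempotent of $\fy$ then has Poincar\'e square $\rho_\fb(\fy)^2/h(\fy)$. By \cite[Theorem 1.1.1]{F3}, this equals $1/Z(\fy)$.
\end{proof}

\section{The primitive form and change of coordinates}

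Let $\ct$ keep the monomials $z^\beta$ with $\partial\beta=0$. Suppose that $F\in R\{\hbar\}$ is homogeneous of degree one and congruent to $W_0$ modulo $\fm$. Then $\ct(fe^{F/\hbar})$ is a Laurent polynomial in $\hbar$ modulo each $\fm_p$, because $K/\fm_p$ is bounded in degree. Modulo $\fm$ it equals $\ct f$.

\begin{lem}\label{period}
$\ct(\zeta e^{W/\hbar})=1+O(\hbar^{-1})$.
\end{lem}

\begin{proof}
Put $\Pi(\alpha)=\ct(\Theta^{-1}(\alpha)e^{G/\hbar})$. By \eqref{conn}, $\Pi(\nabla_a\alpha)=\hbar\partial_a\Pi(\alpha)$. In particular $\Pi$ kills $\lambda_i\alpha$, and is defined on non-equivariant classes. For $\alpha\in H(X;\C)$, the part of $\Pi(\alpha)$ of order zero is the $H^0$ component of $\alpha$.

We claim that each coefficient $\Pi(\alpha)_{d,I}$ of positive order lies in $\hbar^{-1}\C[\hbar^{-1}]$. We use induction on the order, and within it descending induction on $\deg\alpha$. If $I_a>0$, then $\hbar I_a\Pi(\alpha)_{d,I}$ is a linear combination of coefficients of lower order. If $I=0$, choose $j$ with $d_j\ne0$. Then $\hbar d_j\Pi(\alpha)_{d,0}$ is $\Pi(u_j\cup\alpha)_{d,0}$ plus such a combination. This proves the claim. The lemma is the case $\alpha=1$.
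\end{proof}

If $X$ is nef and $w=0$, homogeneity forces $\zeta\in K$, and Lemma \ref{period} gives $\zeta=1$. This recovers the equality $Z=h$ of \cite{F3} in that case.

\begin{proof}[Proof of Theorem \ref{thm:coord}]
We use a formal version of Moser's argument. Call
\[
\Xi:z^\beta\mapsto z^\beta\exp\langle\partial\beta,\xi\rangle
\]
a coordinate change if $\xi\in(\fm R)^n$ is homogeneous of degree zero. Coordinate changes form a group. They act on differential forms and commute with $d=\sum_i d\log y_i\wedge\theta_i$. They preserve the constant term of a top form, because $x_k\Omega$ is exact for $k\ne0$ and $\Xi(\Omega)-\Omega$ is exact.

Suppose that we have found $\Xi$ such that, with $W'=\Xi(W)$,
\begin{equation}\label{step}
\Xi(\zeta\Omega)=(1+f)\Omega+(\hbar d+dW'\wedge)\chi,\qquad f\in\fm_pR\{\hbar\},
\end{equation}
where $f$ and $\chi$ are homogeneous. For $p=1$ we can take $\Xi={\rm id}$. Multiply \eqref{step} by $e^{W'/\hbar}$ and take constant terms. The term with $\chi$ contributes zero. The left side gives $1+O(\hbar^{-1})$ by Lemma \ref{period}, and so does the term $\Omega$. Hence $\ct f$ is $O(\hbar^{-1})$ modulo $\fm_{p+1}$. It is also a polynomial in $\hbar$, so it vanishes modulo $\fm_{p+1}$.

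Work modulo $\fm_{p+1}$ and write $f=\sum_r\hbar^rf_r$. Since $\theta_ix_k=k_ix_k$, each $f_r$ has the form $\sum_i\theta_ig_i$, where the $g_i$ have order $p$ and no constant term. For $r\ge1$ we can change $\chi$ so as to replace $\hbar^rf_r$ by $-\hbar^{r-1}\sum_ig_i\theta_iW_0$. This again has no constant term, as one sees in $R_0$. Descending on $r$, we reduce to the case where $f=\sum_i\theta_ig_i$ is independent of $\hbar$.

The coordinate change with $\xi=-g$ sends $(1+f)\Omega$ to $\Omega$ modulo $\fm_{p+1}$. Applying it to \eqref{step} gives the same relation for $p+1$. Both $\Xi$ and $\chi$ change only by terms in $\fm_p$. In the limit we obtain \eqref{step} with $f=0$.

Every monomial $Q^dw^Ix_k$ of $\xi_i$ has $d\ne0$ or $k\ne0$, since it has degree zero and positive order. So $\exp(\xi_i)_\fb$ converges in $A$. By Lemma \ref{spec}, $\Xi$, its inverse and the relation \eqref{step} specialize at every $\fb$. At $\hbar=0$, the relation says that $\Xi_\fb(\rho_\fb\Omega)$ equals $\Omega$ modulo the Jacobian ideal. The last assertion of the theorem follows from \eqref{res} and the coordinate invariance of residues.
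\end{proof}

Together with Section \ref{sec:F3}, this completes the proof of Theorem \ref{main}.

\chapter{Appendix}

\section{Locality of disk counts}

Let $Y$ be a compact toric manifold with compact torus $\mathbf T$ and Lagrangian orbit $L$. Let $\cM_k(\gamma;\bp)$ be the moduli space of stable disks of class $\gamma\ne0$, with $k$ boundary marked points and with interior marked points on the cycles $\bp$. For $k\ge1$ the action of $\mathbf T$ is free. The quotient $\cM_1(\gamma;\bp)/\mathbf T$ has even virtual dimension
\[
\delta(\gamma,\bp)=2\Big(|\gamma|-1-\sum_{a\in\bp}(\dim a-1)\Big).
\]
The boundary of $\cM_1(\gamma;\bp)$ is the union of the spaces
\begin{equation}\label{bd}
\cM_1(\gamma_1;\bp_1)\times_L\cM_2(\gamma_2;\bp_2),\qquad\delta(\gamma_1,\bp_1)+\delta(\gamma_2,\bp_2)=\delta(\gamma,\bp)-2.
\end{equation}
Both $\gamma_i$ are nonzero, since the cycles are disjoint from $L$. We call the finitely many pairs obtained by iterating \eqref{bd}, together with $(\gamma,\bp)$ itself, the \emph{summands} of $(\gamma,\bp)$.

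The number $c(\gamma;\bp)$ is defined by two choices for these summands \cite[Sections 2.3 and 4.3]{F3}.
\begin{enumerate}
\item[(a)] Finite-dimensional obstruction spaces $\mathcal E$ for maps $u$ near the moduli spaces. They vary smoothly, are upper semicontinuous in the center of the chart, and make the equation $\bar\partial u\in\mathcal E$ transverse. They are equivariant under $\mathbf T$ and under relabelling of interior points. They are independent of the boundary marked points, and additive over disk components with their attached spheres. The solutions of $\bar\partial u\in\mathcal E$ form the Kuranishi charts.
\item[(b)] Equivariant transverse multisections that are pulled back from $\cM_1$ and compatible with \eqref{bd}.
\end{enumerate}
For $\delta(\gamma,\bp)=0$, the number $c(\gamma;\bp)$ is the weighted count of zeros on $\cM_1(\gamma;\bp)/\mathbf T$.

\begin{lem}\label{indep}
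The number $c(\gamma;\bp)$ is independent of the choices {\rm(a)} and {\rm(b)}, of $L$, and of the toric K\"ahler form.
\end{lem}

Independence of (b) is \cite[Lemma 6.8]{F2}. We run its cobordism argument while also varying (a), as is done without a torus action in \cite[Section 9]{F4}.

\begin{proof}
The complex torus permutes the orbits $L$ transitively and preserves the cycles. The K\"ahler form is used only for compactness. It thus suffices to compare two choices of (a) and (b), with obstruction spaces $\mathcal E^0$ and $\mathcal E^1$.

The construction of \cite[Section 4.3]{F3} provides a third system in general position with respect to both. So we may assume that $\mathcal E^0\cap\mathcal E^1=0$. On $[0,1]\times\cM_k$, use
\[
\mathcal E^0\ \text{ for }s<\tfrac13,\qquad\mathcal E^0\oplus\mathcal E^1\ \text{ for }\tfrac13\le s\le\tfrac23,\qquad\mathcal E^1\ \text{ for }s>\tfrac23.
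\]
This choice is upper semicontinuous. It gives equivariant Kuranishi structures that are compatible with the forgetful maps and with \eqref{bd}, taken over $[0,1]$.

We extend the two given systems of multisections over $[0,1]\times\cM_1/\mathbf T$ by induction on the area of the summand. We require transversality when $\delta\le0$, and take any compatible extension when $\delta>0$. A transverse extension has no zeros when $\delta\le-2$, because the dimension $\delta+1$ is negative.

If $\delta\le0$, one factor of each space \eqref{bd} has $\delta\le-2$. Its multisection has no zeros by induction, and the same holds for the pullback to $\cM_2$. The multisection prescribed along \eqref{bd} is therefore nowhere zero, hence transverse, and a transverse extension exists. For $(\gamma,\bp)$ itself, the zero set is a compact weighted one-dimensional cobordism that avoids \eqref{bd}. So the two counts agree.
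\end{proof}

\begin{prop}\label{local}
Let $U\subset Y$ and $U'\subset Y'$ be invariant open subsets of compact toric manifolds, with a toric isomorphism $U\cong U'\times(\C^*)^r$. Let $\gamma'$ be a disk class in $U'$, and let $\gamma$ be its product with a constant disk. Let $\bp'$ be a list of invariant cycles of $Y'$ that meet $U'$, and $\bp$ the corresponding list in $Y$. Suppose that all stable disks of class $\gamma$ lie in $U$, and that all those of class $\gamma'$ lie in $U'$. Then $c(\gamma;\bp)=c(\gamma';\bp')$.
\end{prop}

\begin{proof}
By Lemma \ref{indep}, we may take $L=L'\times(S^1)^r$. A stable disk of a summand can be completed to a stable disk of the whole class, because the torus acts transitively on $L$. So the hypothesis holds for all summands. A holomorphic map from a bordered curve of genus zero to $(\C^*)^r$, with boundary on $(S^1)^r$, is constant. Hence every relevant moduli space of $Y$ is the product of the corresponding one of $Y'$ with $(S^1)^r$.

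Make the choices (a) and (b) for $Y'$. A map near a moduli space of $Y$ has the form $u=(u',u'')$, where $u''$ is nearly constant. Put $\mathcal E(u)=\mathcal E'(u')\oplus0$. The linearized operator in the direction of $u''$ is $\bar\partial$ on the trivial pair $(\C^r,\mathbb R^r)$. It is surjective, with the constants as kernel. So $\mathcal E$ satisfies (a).

The equation $\bar\partial u\in\mathcal E(u)$ says that $\bar\partial u'\in\mathcal E'(u')$ and that $u''$ is constant. Thus each chart for $Y$ is the product of a chart for $Y'$ with $(S^1)^r$. The obstruction bundles, Kuranishi maps and normal bundles of the cycles are pulled back from $Y'$. Pulling back the multisections gives a choice (b).

The two zero sets have the same quotients by their tori. Their orientations agree, because both are defined by the invariant trivialization of the tangent bundle of the orbit, and the extra factor $\mathbb R^r$ occurs both in the index and in $TL$. The proposition now follows from Lemma \ref{indep}.
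\end{proof}

\begin{thebibliography}{CLLT}
\bibitem[Au]{Au} D. Auroux, \emph{Special Lagrangian fibrations, wall-crossing, and mirror symmetry}, Surv. Differ. Geom. 13 (2009).
\bibitem[CLLT]{CLLT} K. Chan, S.-C. Lau, N. C. Leung, H.-H. Tseng, \emph{Open Gromov--Witten invariants, mirror maps, and Seidel representations for toric manifolds}, Duke Math. J. 166 (2017).
\bibitem[CLS]{CLS} C.-H. Cho, S. Lee, H.-S. Shin, \emph{Pairings in mirror symmetry between a symplectic manifold and a Landau--Ginzburg B-model}, arXiv:1810.11172.
\bibitem[CO]{CO} C.-H. Cho, Y.-G. Oh, \emph{Floer cohomology and disc instantons of Lagrangian torus fibers in Fano toric manifolds}, Asian J. Math. 10 (2006).
\bibitem[CCIT]{CCIT} T. Coates, A. Corti, H. Iritani, H.-H. Tseng, \emph{Hodge-theoretic mirror symmetry for toric stacks}, J. Differential Geom. 114 (2020).
\bibitem[F1]{F1} K. Fukaya, Y.-G. Oh, H. Ohta, K. Ono, \emph{Lagrangian Floer theory on compact toric manifolds I}, Duke Math. J. 151 (2010).
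\bibitem[F2]{F2} K. Fukaya, Y.-G. Oh, H. Ohta, K. Ono, \emph{Lagrangian Floer theory on compact toric manifolds II: bulk deformations}, Selecta Math. 17 (2011).
\bibitem[F3]{F3} K. Fukaya, Y.-G. Oh, H. Ohta, K. Ono, \emph{Lagrangian Floer theory and mirror symmetry on compact toric manifolds}, Ast\'erisque 376 (2016), arXiv:1009.1648.
\bibitem[F4]{F4} K. Fukaya, Y.-G. Oh, H. Ohta, K. Ono, \emph{Construction of Kuranishi structures on the moduli spaces of pseudo holomorphic disks: II}, arXiv:1808.06106.
\bibitem[Gi]{Gi} A. Givental, \emph{Equivariant Gromov--Witten invariants}, Internat. Math. Res. Notices (1996).
\bibitem[GI]{GI} E. Gonz\'alez, H. Iritani, \emph{Seidel elements and potential functions of holomorphic disc counting}, arXiv:1301.5454.
\bibitem[GH]{GH} P. Griffiths, J. Harris, \emph{Principles of algebraic geometry}, Wiley, 1978.
\bibitem[Gr]{Gr} M. Gross, \emph{Mirror symmetry for $\mathbb P^2$ and tropical geometry}, Adv. Math. 224 (2010).
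\bibitem[HLZ]{HLZ} H. Hong, Y.-S. Lin, J. Zhao, \emph{Bulk-deformed potentials for toric Fano surfaces, wall-crossing and period}, arXiv:1812.08845.
\bibitem[I1]{I1} H. Iritani, \emph{Shift operators and toric mirror theorem}, Geom. Topol. 21 (2017).
\bibitem[I2]{I2} H. Iritani, \emph{A mirror construction for the big equivariant quantum cohomology of toric manifolds}, Math. Ann. 368 (2017).
\bibitem[Ji]{Ji} H. Jing, \emph{On SYZ mirrors of Hirzebruch surfaces}, arXiv:2504.01889.
\bibitem[KLZ]{KLZ} Y. Kim, S.-C. Lau, X. Zheng, \emph{$T$-equivariant disc potential and SYZ mirror construction}, Adv. Math. 430 (2023).
\bibitem[Ph]{Ph} F. Pham, \emph{La descente des cols par les onglets de Lefschetz, avec vues sur Gauss--Manin}, Ast\'erisque 130 (1985).
\bibitem[Sa]{Sa} K. Saito, \emph{Period mapping associated to a primitive form}, Publ. Res. Inst. Math. Sci. 19 (1983).
\bibitem[Si]{Si} B. Siebert, \emph{Algebraic and symplectic Gromov--Witten invariants coincide}, Ann. Inst. Fourier 49 (1999).
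\bibitem[Sm]{Sm} J. Smith, \emph{Quantum cohomology and closed-string mirror symmetry for toric varieties}, arXiv:1802.00424.
\end{thebibliography}
\end{document}
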